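# Continuity for doubly nonlinear parabolic equations with an arbitrary monotone graph: the sharp threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bounded weak solutions of $\partial_t\beta(u)-\operatorname{div}A(x,t,u,\nabla u)\ni f$ in $N$ space dimensions, where $A$ is a measurable field of $p$-Laplacian type. We prove that solutions are continuous for every coercive maximal monotone graph $\beta$ if and only if $p\ge 2N/(N+1)$. For $p=2$ this settles the case left open by DiBenedetto and Vespri in 1995. Below the threshold, continuity fails already for the two-phase Stefan problem. More generally, for graphs whose inverse is $1/q$-Hölder, the sharp condition is $q(N-p)\le N(p-1)$. For $p\ge N$, strict monotonicity of $\beta$ suffices.

## 1. Introduction

Let $N\ge1$, $1<p<\infty$, and let $\beta$ be a maximal monotone graph in $\mathbb R\times\mathbb R$. We consider

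$$\partial_t w-\operatorname{div}F=f,\qquad w\in\beta(u),\tag{1.1}$$

where $F=A(x,t,u,\nabla u)$ is modelled on $|\nabla u|^{p-2}\nabla u$. In phase transitions, $u$ is the temperature and $w$ the enthalpy.

Uchida [18] proved that the Dirichlet problem is solvable for every $p$ and every graph with $0\in\beta(0)$, and that $u$ and $w$ are bounded when the data are. The regularity theory has not reached this generality. Gianazza and Liao [7] call continuity of $u$ for a general graph the "ultimate goal" of that theory, and record it as open.

### Previous results

- For $p=2$ and a graph with one jump, continuity is due to Caffarelli–Evans [3], DiBenedetto [5], Sacks [17] and Ziemer [20]. For $p>2$, see Urbano [19] and Baroni–Kuusi–Urbano [2].
- For $p=2$ and a general coercive graph, DiBenedetto and Vespri [6] proved continuity for general operators when $N=2$. For $N\ge3$ they use a comparison function and treat only the Laplacian. See [9] for extensions to certain linear operators.
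- Finitely many jumps were treated by Gianazza–Vespri [10] for $p=2$ and by Gianazza–Liao [7] for $p\ge2$. The sequel [8] also allows infinite derivatives at the transition temperatures.
- For $p<2$ and one jump, the argument of Henriques–Urbano [11] has a gap. Li [12] identified it, proved continuity for $p$ near $2$, and left the full range $1<p<2$ open. Liao [13] proved continuity for $2N/(N+1)<p<2$.

### Results

Write $Q_r=B_r\times(-r^p,0)$. A *weak solution* on a bounded cylinder is a pair of bounded functions $(u,w)$ with $\nabla u\in L^p$ and $w\in\beta(u)$ a.e., which satisfies (1.1) in distributions. We assume neither a time derivative nor approximability by regular solutions.

The functions $F$ and $f$ are only measurable. With constants $\Lambda,M\ge1$, they satisfy

$$F\cdot\nabla u\ge|\nabla u|^p,\qquad |F|\le\Lambda|\nabla u|^{p-1},\qquad |f|\le M,\tag{1.2}$$

or, more generally,

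$$F\cdot\nabla u\ge|\nabla u|^p-M,\qquad |F|\le\Lambda|\nabla u|^{p-1}+M,\qquad |f|\le M(1+|\nabla u|^{p-1}).\tag{1.3}$$

On the graph we assume, for some nondecreasing $\theta:(0,\infty)\to(0,\infty)$, that

$$w_1-w_2\ge\theta(u_1-u_2)\quad\text{whenever } w_i\in\beta(u_i),\ u_1>u_2,\ |u_i|,|w_i|\le M.\tag{1.4}$$

Every strictly increasing graph satisfies (1.4) for some $\theta$. We call $\beta$ *$q$-coercive* if $\theta(s)=cs^q$ with $c>0$ and $q\ge1$. The usual coercivity is $q=1$. No upper bound is placed on the increments of $\beta$, so dense jumps and Cantor parts are allowed. The *data* are $N,p,\Lambda,M,\theta$.

**Theorem 1.** *Let $(u,w)$ be a weak solution in $Q_1$ with $|u|,|w|\le M$. Assume one of the following:*

*(I) $\beta$ is $q$-coercive, $q(N-p)\le N(p-1)$, and (1.3) holds;*

*(II) $p\ge N$, (1.4) holds with an arbitrary $\theta$, and (1.2) holds.*

*Then $\operatorname{ess\,osc}_{Q_r}u\le\varpi(r)$ for $0<r<1$, where $\varpi$ depends only on the data and $\varpi(0+)=0$. In particular, for every locally bounded local weak solution, $u$ has a continuous representative.*

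*If (1.2) holds and $\beta$ is $q$-coercive with $q\le p-1$, then for small $r$ one can take*

$$\varpi(r)=C\big(\log\tfrac1r\big)^{-\sigma}\quad(q<p-1),\qquad \varpi(r)=C\big(\log\log\tfrac1r\big)^{-1/(p-1)}\quad(q=p-1),$$

*with $C,\sigma>0$ depending only on the data.*

**Theorem 2.** *Let $q\ge1$ and $q(N-p)>N(p-1)$, and let $H$ be the Heaviside graph. For every $\lambda>0$ there are $h,\rho>0$ such that the equation*

$$\partial_t\beta(u)-\Delta_pu\ni0,\qquad \beta(u)=|u|^{q-1}u+\lambda H(u-h),$$

*has a bounded local weak solution on $\mathbb R^N\times\mathbb R$ with*

$$u=h\ \text{ on }\{t<0,\ |x|\le\rho|t|^{1/p}\},\qquad u=0\ \text{ on }\{t>0\}.$$

*Thus $u$ is essentially discontinuous at the origin. If $q=1$, then also $\partial_tu\in L^2_{\rm loc}$.*

The graph in Theorem 2 is $q$-coercive, so the condition in (I) is sharp, including its endpoint. We note four consequences.

1. Continuity holds for all coercive graphs if and only if $p\ge 2N/(N+1)$. This includes $p=2$ in every dimension, with coefficients measurable in space and time.
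2. The same threshold is exact for the two-phase Stefan problem, since for $q=1$ the function $u-h$ in Theorem 2 solves that problem. This answers the question left by [11, 12, 13].
3. For $p\ge N$ and under (1.2), continuity holds exactly for strictly increasing graphs. Indeed, if $\beta$ is constant on an interval, any measurable $u=u(t)$ with values in that interval is a solution.
4. The bounded solutions of [18, Theorems 2.1 and 2.4] satisfy (1.3) after normalization. They are therefore continuous in the interior for every graph in (I).

We do not claim that the explicit moduli are optimal.

### Method

Energy estimates for (1.1) at a fixed level of $u$ depend on the fine behaviour of $\beta$ near that level. We instead truncate at a *time-dependent quantile* of the solution. The time derivative then becomes the derivative of a bounded functional, whatever $\beta$ is. This gives an elliptic De Giorgi estimate in $L^p_tL^\infty_x$ (Section 3).

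Sections 4 and 5 carry the resulting bound from good times to all times, again with constants independent of $\beta$. The threshold enters only in Section 6, where it keeps enthalpy from escaping to spatial infinity in finite time.

Differentiating the integral of a decreasing rearrangement in time is a device of parabolic symmetrization; see Mossino–Rakotoson [16]. We combine a localized form of it with Moser's logarithmic transformation [15].

Throughout, suprema and oscillations are essential. The *cutoff between $B_{r'}$ and $B_r$* equals $1$ on $B_{r'}$, vanishes outside $B_r$, and is linear in $|x|$ in between.

## 2. Entropy inequalities

By (1.4), the part of $\beta$ in $[-M,M]^2$ is the graph $u=\varphi(w)$ of a continuous nondecreasing function. Extend $\varphi$ to $\mathbb R$ by constants. Then $|\varphi|\le M$ and

$$a-b\ge\theta(\varphi(a)-\varphi(b))\quad\text{whenever }\varphi(a)>\varphi(b).\tag{2.1}$$

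We use only this formulation. It is invariant under $(u,w)\mapsto(-u,-w)$. The scaling $(x,t)\mapsto(rx,r^pt)$ preserves $\varphi$ and the first two conditions in (1.2), and multiplies $f$ by $r^p$.

We start with the chain rule of Alt and Luckhaus [1].

**Lemma 2.1.** *Let $\gamma$ be Lipschitz and $\Psi'=\gamma\circ\varphi$. Under (1.3),*

$$\partial_t\Psi(w)-\operatorname{div}(\gamma(u)F)+\gamma'(u)F\cdot\nabla u=\gamma(u)f\quad\text{in }\mathcal D'.$$

*Proof.* By linearity we may take $\gamma$ nondecreasing, so that $\Psi$ is convex. Put $F_h=h^{-1}\int_t^{t+h}F$, and define $f_h$ likewise. For $0\le\xi\in C_c^\infty$ and small $h\neq0$,

$$\iint[\Psi(w(t+h))-\Psi(w(t))]\xi\ge\iint[w(t+h)-w(t)]\gamma(u)\xi=h\iint\big[f_h\gamma(u)\xi-F_h\cdot\nabla(\gamma(u)\xi)\big].$$

Divide by $h$, and let $h\downarrow0$ and $h\uparrow0$. ∎

From here to the end of Section 7 we assume (1.2).

### Logarithmic variables

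Let the solution be given on $B\times I$, with $-M\le w_-\le w\le w_+\le M$. Put $u_\pm=\varphi(w_\pm)$. Given $\delta>0$ with

$$|f|\le\delta^{p-1},$$

define

$$z=-\log(u_+-u+\delta),\qquad y=-\int_w^{w_+}(u_+-\varphi(\sigma)+\delta)^{1-p}\,d\sigma\le0.$$

Then

$$\delta^{p-1}|y|\le w_+-w\le e^{-(p-1)z}|y|.\tag{2.2}$$

On $[w_-,w_+]$, $y$ is a strictly increasing continuous function of $w$. Hence $z=Z(y)$, where $Z$ is continuous and nondecreasing and $Z(0)=\log(1/\delta)$. Extend $Z$ to $\mathbb R$ with slope one, and set

$$b(k)=\max Z^{-1}(k),\qquad L(k)=-b(k).$$

The function $b$ is increasing and right-continuous, and $\{z>k\}=\{y>b(k)\}$. Also $L(k)>0$ for $k<Z(0)$.

The number $L(k)$ measures the weighted enthalpy stored above the level $k$. For $\delta<e^{-k}\le u_+-u_-$,

$$L(k)=\int_{\{\sigma<w_+:\ u_+-\varphi(\sigma)+\delta<e^{-k}\}}(u_+-\varphi(\sigma)+\delta)^{1-p}\,d\sigma.\tag{2.3}$$

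Consequently,

$$e^{(p-1)k}\,\theta(e^{-k}/2)\le L(k)\le2M\delta^{1-p}\qquad\text{if }2\delta\le e^{-k}\le u_+-u_-.\tag{2.4}$$

Put $G=e^{(p-1)z}F$ and $g=e^{(p-1)z}f$. Then

$$G\cdot\nabla z\ge|\nabla z|^p,\qquad |G|\le\Lambda|\nabla z|^{p-1},\qquad |g|\le1.$$

In particular, $G=0$ a.e. on each level set of $z$. Let $S$ be Lipschitz and vanish near $-\infty$. Lemma 2.1 with $\gamma(u)=e^{(p-1)z}S(z)$ gives

$$\partial_t\int_{-\infty}^yS(Z(\ell))\,d\ell-\operatorname{div}(S(z)G)+\big[(p-1)S(z)+S'(z)\big]G\cdot\nabla z=S(z)g.\tag{2.5}$$

Let $\mathcal T$ be the set of Lebesgue points of $t\mapsto w(t)\in L^1(B)$. It has full measure and does not depend on $\delta$.

For a Lipschitz function $\zeta(x)\ge0$ vanishing on $\partial B$, define

$$\mathcal R(k,t)=\int_{\{z(t)>k\}}\big(\Lambda|\nabla z|^{p-1}|\nabla\zeta|-(p-1)|\nabla z|^p\zeta\big)\,dx.$$

The gradient of $z$ vanishes a.e. on the preimage of any null set. So $\mathcal R$ is continuous in $k$ for a.e. $t$. For the same reason, the image of $|\nabla z|^p\zeta\,dx\,dt$ under $(x,t)\mapsto(z,t)$ has an integrable density $D(k,t)\ge0$. Thus, for a.e. $t$ and all $k_1<k_2$,

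$$\int_{k_1}^{k_2}D(k,t)\,dk=\int_{\{k_1<z(t)<k_2\}}|\nabla z|^p\zeta\,dx.$$

**Until the end of Section 5, the constants $c,C,C_i$ depend only on $N,p,\Lambda$.**

**Lemma 2.2.** *(i) Let $t_1<t_2$ lie in $\mathcal T$, and let $\ell(t)$ be affine with slope one. Then*

$$\int(y(t_2)-\ell(t_2))_+\zeta\le\int(y(t_1)-\ell(t_1))_+\zeta+\int_{t_1}^{t_2}\mathcal R(Z(\ell(t)),t)\,dt.$$

*(ii) Let $\zeta=\psi^p$ for a cutoff $\psi$, and put $m(k,t)=\int(y(t)-b(k))_+\zeta$. For a.e. $k$, the function $m(k,\cdot)$ agrees on $\mathcal T$ with an absolutely continuous function, and*

$$\partial_tm(k,t)+D(k,t)\le C\int_{\{z(t)>k\}}(\psi^p+|\nabla\psi|^p).$$

*Proof.* (i) We need an entropy inequality of Carrillo's type [4] at every level of $y$, including levels inside a jump of $\beta$. Fix $\ell\in\mathbb R$. Put $k=Z(\ell)$, $Z^{-1}(k)=[a,b]$, and

$$\mathcal L=\operatorname{div}(\chi_{\{z>k\}}G)-(p-1)\chi_{\{z>k\}}G\cdot\nabla z.$$

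In (2.5), let nondecreasing functions $S$ converge to $\chi_{(k,\infty)}$, and then to $\chi_{[k,\infty)}$. The nonnegative terms $S'(z)G\cdot\nabla z$ converge in distributions because all the other terms do. We obtain measures $\mu^\pm\ge0$ with

$$\partial_t(y-b)_+=\mathcal L+g\chi_{\{z>k\}}-\mu^+,\qquad \partial_t(y-a)_+=\mathcal L+g\chi_{\{z\ge k\}}-\mu^-.$$

So $Y=(y-a)_+-(y-b)_+$ satisfies $\partial_tY\le\mu^++\chi_{\{z=k\}}$. Mollify this inequality, multiply by $\chi_{\{Y_\varepsilon>\ell-a\}}$, and let $\varepsilon\to0$. This gives

$$\partial_t(Y-(\ell-a))_+\le\mu^++\chi_{\{z=k,\ y\ge\ell\}}.$$

Now $(y-\ell)_+=(y-b)_++(Y-(\ell-a))_+$, and $G=0$ a.e. on $\{z=k\}$. Therefore

$$\partial_t(y-\ell)_+-\operatorname{div}(\chi_{\{y>\ell\}}G)+(p-1)\chi_{\{y>\ell\}}G\cdot\nabla z\le\chi_{\{y\ge\ell\}}.\tag{2.6}$$

Let $\varrho_\varepsilon$ be a mollifier. Test (2.6) with $\xi(x,t)\varrho_\varepsilon(\ell-\ell(t))$, where $\xi\ge0$, and integrate in $\ell$. The term from differentiating $\varrho_\varepsilon$ in time cancels the right side, because

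$$\int(y-\ell)_+\varrho_\varepsilon'(\ell-\ell(t))\,d\ell=\int\chi_{\{y\ge\ell\}}\varrho_\varepsilon(\ell-\ell(t))\,d\ell.$$

Let $\varepsilon\to0$, noting that $G=0$ a.e. on $\{y=\ell(t)\}$. We get (2.6) with $\ell(t)$ in place of $\ell$ and with right side zero. Integration against $\zeta$ gives (i).

(ii) Take $S(z)=\int_{-\infty}^z\pi(k)\,dk$ with arbitrary $\pi\in C_c^\infty(\mathbb R)$. Then

$$\int_{-\infty}^yS(Z(\ell))\,d\ell=\int\pi(k)(y-b(k))_+\,dk.$$

Hence (2.5) gives, for a.e. $k$,

$$\partial_tm+\widetilde D=\int_{\{z>k\}}\big(g\zeta-G\cdot\nabla\zeta-(p-1)\zeta\,G\cdot\nabla z\big)\quad\text{in }\mathcal D'(I).$$

Here $\widetilde D\ge D$ is defined like $D$, with $G\cdot\nabla z$ in place of $|\nabla z|^p$. Young's inequality finishes the proof. ∎

We also use the Sobolev–Poincaré inequality in the following form. If $\frac12\le r\le3$ and $v\in W^{1,1}(B_r)$ vanishes on a set of measure at least $\nu$, then

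$$\|v\|_{L^{N/(N-1)}(B_r)}\le C\nu^{-1}\|\nabla v\|_{L^1(B_r)}.\tag{2.7}$$

For $N=1$ the norm on the left is the $L^\infty$ norm.

## 3. De Giorgi's method with quantile levels

**Proposition 3.1.** *Let $(y,z)$ be defined on $B_2\times I$. Let $\kappa<Z(0)$, $\nu>0$ and $0<s\le|B_3|$. Suppose that for all $t$ in a set $E\subset I$ of positive measure,*

$$|\{z(t)>\kappa\}\cap B_2|\le s,\qquad |\{z(t)\le\kappa\}\cap B_1|\ge\nu.$$

*Then*

$$\Big\|\big(\sup_{B_1}z(t)-\kappa\big)_+\Big\|_{L^p(E)}\le C_1\nu^{-1}s^{\frac1{2N}}\big(L(\kappa)+|I|\big)^{1/p}.$$

*In particular, there is $t'\in E\cap\mathcal T$ with*

$$\sup_{B_1}z(t')\le\kappa+C_1\nu^{-1}s^{\frac1{2N}}\Big(\frac{L(\kappa)+|I|}{|E|}\Big)^{1/p}.\tag{3.1}$$

*Proof.* For $n\ge0$ put

$$r_n=1+\frac1{n+1},\qquad \lambda_n=(n+1)(n+2),\qquad s_n=2^{-n}s.$$

Let $\psi_n$ be the cutoff between $B_{r_{n+1}}$ and $B_{r_n}$, so that $|\nabla\psi_n|\le\lambda_n$. Put $\zeta_n=\psi_n^{2Np}$. Define the measurable functions

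$$\ell_n(t)=\min\Big\{\ell\ge b(\kappa):\int_{\{y(t)>\ell\}}\zeta_n\le s_n\Big\},\qquad k_n(t)=Z(\ell_n(t))\ge\kappa.$$

We have $\{z>k_n\}\subset\{y>\ell_n\}$ and $\{y\ge\ell_n\}\subset\{z\ge k_n\}$. Hence

$$\int_{\{z(t)>k_n(t)\}}\zeta_n\le s_n,\qquad\text{and}\qquad\int_{\{z(t)\ge k_n(t)\}}\zeta_n\ge s_n\ \text{ if }k_n(t)>\kappa.\tag{3.2}$$

*Step 1: an energy estimate at the level $k_n(t)$.* Define

$$\mathcal K(t)=\min_{\ell\ge b(\kappa)}\Big\{s_n\ell+\int(y(t)-\ell)_+\zeta_n\Big\}.$$

The expression in braces is convex in $\ell$, with right derivative $s_n-\int_{\{y>\ell\}}\zeta_n$. So $\ell_n(t)$ is a minimizer. Since $y\le0$ and $\ell=0$ is admissible,

$$-s_nL(\kappa)\le\mathcal K\le0.$$

Let $t,t+h\in\mathcal T$ with $h>0$. Use $\ell_n(t)+h$ as a competitor at time $t+h$. By Lemma 2.2(i) with $\zeta=\zeta_n$,

$$\frac{\mathcal K(t+h)-\mathcal K(t)}h\le s_n+\frac1h\int_0^h\mathcal R\big(Z(\ell_n(t)+\sigma),t+\sigma\big)\,d\sigma.$$

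Integrate over those $t$ with $t,t+h\in I$. The integral of the left side is at least $-s_nL(\kappa)$.

For any compact interval $J$, the map $t\mapsto\mathcal R(\cdot,t)$ belongs to $L^1(I;C(J))$. Translations are continuous in this space. Together with dominated convergence, this allows us to let $h\to0$ on the right. No regularity of $\ell_n(t)$ is needed. We obtain

$$-\int_I\mathcal R(k_n(t),t)\,dt\le s_n(L(\kappa)+|I|).$$

Young's inequality gives

$$\mathcal R(k_n,t)\le-\frac{p-1}2\int_{\{z>k_n\}}|\nabla z|^p\zeta_n+C\lambda_n^p\int_{\{z>k_n\}}\zeta_n^{1-\frac1{2N}}.$$

By Hölder's inequality and (3.2), the last integral is at most $Cs_n^{1-1/(2N)}$. Therefore

$$\int_I\int_{\{z(t)>k_n(t)\}}|\nabla z|^p\zeta_n\le C\lambda_n^ps_n^{1-\frac1{2N}}(L(\kappa)+|I|).\tag{3.3}$$

*Step 2: summing the gaps.* Let $t\in E$. Then $k_0(t)=\kappa$. Apply (2.7) to $(z-k_n(t))_+$ on $B_{r_{n+1}}$. This ball supports $\zeta_{n+1}$, and $\zeta_n=1$ on it. Using (3.2) for $n$ and $n+1$, we get

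$$(k_{n+1}-k_n)_+\,s_{n+1}^{1-\frac1N}\le C\nu^{-1}s_n^{1-\frac1p}\Big(\int_{\{z>k_n\}}|\nabla z|^p\zeta_n\Big)^{1/p}.$$

Since $\frac1N-\frac1{2Np}\ge\frac1{2N}$, estimate (3.3) yields

$$\|(k_{n+1}-k_n)_+\|_{L^p(E)}\le C\nu^{-1}\lambda_ns_n^{\frac1{2N}}(L(\kappa)+|I|)^{1/p}.$$

These bounds are summable. Finally, $|\{z(t)>k_n(t)\}\cap B_1|\le s_n\to0$, so

$$\sup_{B_1}z(t)\le\sup_nk_n(t)\le\kappa+\sum_n(k_{n+1}(t)-k_n(t))_+ .\qquad∎$$

## 4. Persistence of a pointwise bound

**Proposition 4.1.** *There is $C_2\ge1$ with the following property. If $t_0\in\mathcal T$ and $y(t_0)\le\ell$ a.e. in $B_1$, then*

$$y\le\ell+C_2T\quad\text{a.e. in }B_{1/2}\times(t_0,t_0+T),$$

*provided the solution is defined on $B_1$ up to time $t_0+T$.*

*Proof.* Take $t_0=0$, and let $A\ge1$ be chosen below. Put

$$\ell_n(t)=\ell+t+AT(1-2^{-n}),\qquad k_n(t)=Z(\ell_n(t)),\qquad r_n=\tfrac12+2^{-n-1}.$$

Let $\psi_n$ be the cutoff between $B_{r_{n+1}}$ and $B_{r_n}$. We apply Lemma 2.2 with $\zeta=\psi_n^p$. Set $E_n(t)=B_{r_n}\cap\{y(t)>\ell_n(t)\}$ and

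$$a_n=\sup_{0<t<T}|E_n(t)|,\qquad d_n=\frac1T\int_0^T\!\!\int_{E_n(t)}|\nabla z|^p.$$

Both sequences are nonincreasing. The set $E_n(t)$ contains $B_{r_n}\cap\{z>k_n(t)\}$, and $\nabla z=0$ a.e. on the rest of $E_n(t)$.

Lemma 2.2(i) for $n=0$, with Young's inequality, gives

$$a_1\le C/A,\qquad d_1\le C.$$

For general $n$, we have $y-\ell_n\ge AT2^{-n-1}$ on $E_{n+1}(t)$. Drop the negative term in $\mathcal R$ and use Hölder's inequality. Lemma 2.2(i) then gives

$$a_{n+1}\le C4^nd_n^{1-1/p}a_n^{1/p}.\tag{4.1}$$

For $k>k_n(0)$ we have $m(k,0)=0$. Integrate Lemma 2.2(ii) over the initial interval $\{t\in(0,T):k_n(t)<k\}$, and then over $k$. By Fubini's theorem,

$$Td_{n+1}\le\int_0^T\!\!\int_{\{z>k_n(t)\}}|\nabla z|^p\psi_n^p\le C2^{np}\int_0^T\!\!\int_{B_{r_n}}(z-k_n(t))_+ .$$

Take $A$ so large that $a_1\le\frac12|B_{1/2}|$. Then (2.7) and Hölder's inequality give, for $n\ge1$,

$$d_{n+1}\le C2^{np}a_n^{\frac1N+1-\frac1p}d_n^{1/p}.\tag{4.2}$$

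Let $X_n=\max(a_n,d_n)$, so that $X_n\le C$ for $n\ge1$. Combining (4.1) and (4.2),

$$X_{n+2}\le C^{n+1}X_n^{1+\varepsilon},\qquad \varepsilon=\frac{p-1}{Np},$$

with $C$ independent of $A$. By (4.2) with $n=1$, $X_2$ is bounded by a negative power of $A$ times a constant. So for a large $A=A(N,p,\Lambda)$, the usual lemma on fast geometric convergence gives $X_{2n}\to0$. Take $C_2=A+1$. ∎

## 5. Expansion of positivity for an arbitrary graph

Propositions 3.1 and 4.1 combine well when $L(k)$ decreases slowly in $k$. The next lemma handles the opposite case, by a maximum principle in the level variable.

**Lemma 5.1.** *Let $2\le r'<r\le3$, $\lambda=(r-r')^{-1}$, $A\ge1$ and $s,\nu>0$. Suppose that for a.e. $t\in(t_0,0)$,*

$$|\{z(t)>\kappa\}\cap B_r|\le s,\qquad |\{z(t)\le\kappa\}\cap B_1|\ge\nu.$$

*There is $C_3$ such that, if*

$$\Delta\ge C_3\big(A\lambda^p\nu^{-p}s^{p/N}\big)^{\frac1{p-1}},\qquad\kappa+2\Delta<Z(0),\qquad L(\kappa+2\Delta)\le\tfrac12L(\kappa+\Delta),$$

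*then $|\{z(t)>\kappa+2\Delta\}\cap B_{r'}|\le s/2$ for a.e. $t\in\big(t_0+\frac{L(\kappa)}{A\lambda},0\big)$.*

*Proof.* Let $\psi$ be the cutoff between $B_{r'}$ and $B_r$, and let $\zeta=\psi^p$. By Lemma 2.2(ii), for a suitable $C\ge1$,

$$\partial_tm+D\le e_0:=CA\lambda^ps\qquad\text{for a.e. }k>\kappa.$$

Let $\kappa\le k_1<k_2$. Apply (2.7) and Hölder's inequality to $\min\{(z-k_1)_+,k_2-k_1\}$ on each ball $B_\rho$ with $r'\le\rho\le r$. Since $\zeta$ is an average of the functions $\chi_{B_\rho}$, we obtain

$$(k_2-k_1)\int_{\{z\ge k_2\}}\zeta\le C\nu^{-1}s^{1/N}\int_{\{k_1<z<k_2\}}|\nabla z|\zeta.\tag{5.1}$$

Fix $t_1<t_2$ in $\mathcal T\cap(t_0,0)$ with $t_2-t_1\ge L(\kappa)/(A\lambda)$. For $\ell\in[b(\kappa),0]$ put

$$V(\ell)=\max\Big\{\frac s4,\ s-\frac s\Delta(Z(\ell)-\kappa)\Big\},$$

$$P(\ell,t)=\int(y(t)-\ell)_+\zeta\,dx-\int_\ell^0V(\ell')\,d\ell'-e_0(t_2-t).$$

The first term of $P$ is at most $sL(\kappa)$, so $P(\cdot,t_1)\le0$. Hence

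$$\int_\kappa^{Z(0)}P(b(k),t_2)_+\,dk\le\int_{t_1}^{t_2}\!\int_{U(t)}(2e_0-D(k,t))\,dk\,dt,\tag{5.2}$$

where $U(t)=\{k\in(\kappa,Z(0)):P(b(k),t)>0\}$.

We claim that the inner integral is nonpositive for a.e. $t$. The function $P(\cdot,t)$ is continuous, and $P(0,t)\le0$. Consider a component of $\{P(\cdot,t)>0\}$ with endpoints $\ell_1<\ell_2$, and put $k_i=Z(\ell_i)$.

At $\ell_2$, $P$ vanishes and its left derivative is nonpositive. Thus

$$\int_{\{y\ge\ell_2\}}\zeta\ge V(\ell_2).$$

At $\ell_1$, either $P$ vanishes and its right derivative is nonnegative, or $\ell_1=b(\kappa)$ and $V(\ell_1)=s$. In both cases

$$\int_{\{y>\ell_1\}}\zeta\le V(\ell_1).$$

It follows that

$$\int_{\{z\ge k_2\}}\zeta\ge\frac s4,\qquad\int_{\{k_1<z<k_2\}}\zeta\le V(\ell_1)-V(\ell_2)\le\frac s\Delta(k_2-k_1).$$

By (5.1) and Hölder's inequality,

$$\int_{k_1}^{k_2}D\,dk\ge\big(c\nu s^{1-\frac1N}\big)^p\Big(\frac\Delta s\Big)^{p-1}(k_2-k_1)\ge2e_0(k_2-k_1),$$

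provided $C_3$ is large. Up to a countable set, $U(t)$ is the disjoint union of these intervals $(k_1,k_2)$. This proves the claim.

By (5.2) and the right-continuity of $b$, we have $P(b(\kappa+\Delta),t_2)\le0$. That is,

$$m(\kappa+\Delta,t_2)\le\tfrac s4L(\kappa+\Delta).$$

On $\{z>\kappa+2\Delta\}$ we have $y-b(\kappa+\Delta)\ge\frac12L(\kappa+\Delta)>0$. Chebyshev's inequality finishes the proof. ∎

**Proposition 5.2.** *For $\nu>0$ and $A\ge1$ there is $K=K(N,p,\Lambda,\nu,A)$ with the following property. Let $(y,z)$ be defined on $B_3\times(-\tau,0)$. Suppose that*

$$|\{z(t)\le\kappa\}\cap B_1|\ge\nu\ \text{ for a.e. }t,\qquad L(\kappa)\le A\tau/2,\qquad\kappa+K<Z(0).$$

*Then $y\le-\frac14L(\kappa+K)$ a.e. in $B_{1/2}\times(-\tau/4,0)$.*

*Proof.* Put $r_n=2+\frac1{n+1}$, $\lambda_n=(n+1)(n+2)$, $s_n=2^{-n}|B_3|$ and $\varepsilon=(8C_2A)^{-1}$. Define

$$\Delta_n=C_3\big(A\lambda_n^p\nu^{-p}s_n^{p/N}\big)^{\frac1{p-1}}+C_1\nu^{-1}s_n^{\frac1{2N}}(1+\varepsilon^{-1})^{1/p}.$$

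Let $\kappa_0=\kappa$, $\kappa_{n+1}=\kappa_n+2\Delta_n$, and $K=2\sum_n\Delta_n<\infty$.

There is a first $n$ such that

$$L(\kappa_{n+1})>\tfrac12L(\kappa_n+\Delta_n).\tag{5.3}$$

Otherwise we would have $0<L(\kappa+K)\le2^{-j}L(\kappa)$ for every $j$.

Apply Lemma 5.1 successively for $j=0,\dots,n-1$. The total waiting time is at most $\frac\tau2\sum_j\lambda_j^{-1}=\frac\tau2$. Therefore

$$|\{z(t)>\kappa_n\}\cap B_2|\le s_n\qquad\text{for a.e. }t\in(-\tau/2,0).$$

Put $\kappa'=\kappa_n+\Delta_n$ and $h=\varepsilon L(\kappa')$, so that $0<h\le\tau/16$. For $t\in(-\tau/4,0]$, apply (3.1) at the level $\kappa'$ with $E=I=(t-2h,t-h)$. We get $t'\in I\cap\mathcal T$ with $z(t')\le\kappa_{n+1}$ on $B_1$. By (5.3), $y(t')\le-\frac12L(\kappa')$ there. Proposition 4.1 now gives

$$y\le-\tfrac12L(\kappa')+2C_2h\le-\tfrac14L(\kappa+K)\quad\text{on }B_{1/2}\times(t-h,t).$$

These intervals cover $(-\tau/4,0)$. ∎

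## 6. Retention of enthalpy

In Sections 6 and 7 we assume (1.2) together with (I) or (II), and constants may depend on all the data.

The idea of passing to a larger ball by an $L^1$ estimate was used by Liao [13] for one jump and supercritical $p$. The following version needs only a lower bound on the increments of $\beta$, and it includes the critical case.

**Proposition 6.1.** *For every $\mu>0$ there is $R\ge2$, depending only on $\mu$ and the data, with the following property. Let the solution be defined on $B_R\times(-2\tau,0)$ with $\tau\le\frac12$. Assume $w\le w_+\le M$ and $|f|\le\mu/(8|B_R|)$. If*

$$\int_{-2\tau}^{-\tau}\!\int_{B_2}(w_+-w)\ge\mu,$$

*then $\int_{B_R}(w_+-w(t))\ge\mu/8$ for a.e. $t\in(-\tau,0)$.*

*Proof.* Put $\omega=w_+-w$ and $v=u_+-u$. Both take values in $[0,2M]$. Suppose that $\int_{B_R}\omega(t_*)<\mu/8$ for some $t_*\in\mathcal T\cap(-\tau,0)$. Let $I=(-2\tau,t_*)$, so $|I|\le1$.

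For $d,\vartheta>0$ put $\Gamma(v)=1+(1+v/d)^{-\vartheta}$. Use Lemma 2.1 with $\gamma(u)=-\Gamma(u_+-u)$ and $\Psi(w_+)=0$. Then $\omega\le\Psi(w)\le2\omega$, and

$$\partial_t\Psi(w)=-\operatorname{div}(\Gamma F)+|\Gamma'|\,F\cdot\nabla u-\Gamma f.$$

Test with $\psi(x)^p$ on $(t,t_*)$, where $0\le\psi\le1$ is Lipschitz and vanishes outside $B_R$. Apply Young's inequality and integrate over $t\in I$. This gives

$$\int_I\!\int\omega\psi^p\le\frac\mu2+C(\vartheta)\,d^{p-1}\int_I\!\int(1+v/d)^{(1+\vartheta)(p-1)}|\nabla\psi|^p.\tag{6.1}$$

*Case $p\ge N$.* Take $d=\vartheta=1$. For large $R$ we can choose $\psi=1$ on $B_2$ with $\int|\nabla\psi|^p$ as small as we wish. Then (6.1) contradicts the hypothesis.

*Case $p<N$.* Put

$$q_*=\frac{N(p-1)}{N-p},\qquad\vartheta=\frac p{N-p},$$

so that $(1+\vartheta)(p-1)=q_*$. Since $q\le q_*$, (2.1) gives $v^{q_*}\le C\omega$.

Let $R=2^J$ and $S_j=\int_I\int_{B_{2^j}}\omega$. Then $S_j\ge\mu$ for $1\le j\le J$. For $1\le j<J$, take $\psi$ to be the cutoff between $B_{2^j}$ and $B_{2^{j+1}}$. Choose $d$ by $d^{p-1}=a\,2^{j(p-N)}$, where $a>0$. The powers of $2^j$ in (6.1) cancel, and

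$$S_j\le\frac\mu2+C\Big(a+a^{-\frac p{N-p}}(S_{j+1}-S_j)\Big).$$

Minimizing over $a$ gives

$$S_{j+1}\ge S_j+cS_j^{N/(N-p)}.$$

Define $\sigma_1=\mu$ and $\sigma_{j+1}=\sigma_j+c\sigma_j^{N/(N-p)}$. Then $\sigma_j\to\infty$, and so $\sigma_{j+1}/\sigma_j\to\infty$. We can therefore fix $J$, depending only on $\mu$ and the data, with $\sigma_J>2M|B_{2^J}|$. This contradicts $\sigma_J\le S_J\le2M|B_{2^J}|$. ∎

## 7. Proof of Theorem 1 under (1.2)

We reduce the oscillation of $w$ for as long as that of $u$ remains large.

**Proposition 7.1.** *For every $\alpha\in(0,1)$ there are $R_*\ge2$, $\rho_*\in(0,\frac12]$ and $\varepsilon_*,\eta>0$, depending only on $\alpha$ and the data, with the following property. If a solution in $Q_{R_*}$ satisfies $|f|\le\varepsilon_*$ and $\operatorname{osc}_{Q_{R_*}}u\ge\alpha$, then*

$$\operatorname{osc}_{Q_{\rho_*}}w\le\operatorname{osc}_{Q_{R_*}}w-\eta.$$

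*Proof.* Let $w_+$ and $w_-$ be the supremum and infimum of $w$ on $Q_{R_*}$. Then $u_+-u_-\ge\alpha$. Put $\kappa=\log(2/\alpha)$. All parameters below depend only on $\alpha$ and the data. We choose $R_*$ and $\varepsilon_*$ at the end, so that each application of the earlier results is admissible.

*Step 1: a good time.* Put

$$C_4=\frac{2C_1}{|B_1|}|B_3|^{\frac1{2N}}4^{1/p},\qquad\delta_1=\frac\alpha4e^{-C_4},\qquad T=2M\delta_1^{1-p}\ge1.$$

At each time, one of the sets $\{u\le u_+-\alpha/2\}$ and $\{u\ge u_-+\alpha/2\}$ fills at least half of $B_1$. One of them does so for at least half of the times in $I=(-2T,-T)$.

Suppose it is the first. Use the logarithmic variables with parameter $\delta_1$. By (2.4), $L(\kappa)\le T$. Hence (3.1) gives a time at which $z\le\kappa+C_4$ on $B_1$, that is, $u_+-u+\delta_1\ge2\delta_1$. The other case is symmetric. So there is $t'\in\mathcal T\cap(-2T,-T)$ such that

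$$u(t')\le u_+-\delta_1\ \text{ on }B_1,\qquad\text{or}\qquad u(t')\ge u_-+\delta_1\ \text{ on }B_1.\tag{7.1}$$

Put $\kappa_1=\log(1/\delta_1)$ and $L_0=4C_2T$. Let $\delta\le\delta_1/2$ be a parameter, to be fixed in Step 4. From now on $(y,z)$ are the logarithmic variables of $(u,w)$ with parameter $\delta$. Let $L^\pm$ be the functions $L$ associated with $\pm(u,w)$ and this $\delta$.

*Step 2: the case where both $L^\pm(\kappa_1)\ge L_0$.* By symmetry, assume the first alternative in (7.1). Then $z(t')\le\kappa_1$ on $B_1$, so $y(t')\le-L_0$ there. Proposition 4.1 gives $y\le-2C_2T\le-1$ on $B_{1/2}\times(-T,0)$. By (2.2),

$$w\le w_+-\delta^{p-1}\quad\text{on }Q_{1/2}.\tag{7.2}$$

In the remaining case we may assume, by symmetry, that

$$L^+(\kappa_1)<L_0.\tag{7.3}$$

*Step 3: the set where $u$ is near $u_-$ is often small.* Let $\hat y,\hat z,\hat L$ be associated with $(-u,-w)$ and the parameter $\alpha/8$. By (2.4),

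$$\hat L(\kappa)\le2M(\alpha/8)^{1-p},\qquad\hat L(\kappa+\log2)\ge b_0:=(\alpha/4)^{1-p}\theta(\alpha/8).$$

Put $\tau=\min\{\frac12,\,b_0/(4C_2)\}$. Choose $s\in(0,\frac12|B_1|]$ so small that

$$\frac{2C_1}{|B_1|}s^{\frac1{2N}}\Big(\frac{2M(\alpha/8)^{1-p}+\tau}{\tau/2}\Big)^{1/p}\le\log2.$$

Suppose that $|\{\hat z(t)>\kappa\}\cap B_2|\le s$ for at least half of the times in $(-2\tau,-\tau)$. By (3.1), at one such time in $\mathcal T$ we have $\hat z\le\kappa+\log2$ on $B_1$, and hence $\hat y\le-b_0$. Proposition 4.1 and (2.2) give

$$w\ge w_-+\tfrac12b_0(\alpha/8)^{p-1}\quad\text{on }B_{1/2}\times(-\tau,0).\tag{7.4}$$

*Step 4: that set is often large.* Suppose that the hypothesis of Step 3 fails. On $\{\hat z>\kappa\}$ we have $u<u_+-\alpha/2$, so $w_+-w\ge\theta(\alpha/2)$. Thus Proposition 6.1 applies with $\mu=\frac12\tau s\,\theta(\alpha/2)$. Let $R$ be the radius it provides, and put $c_0=\mu/(16|B_R|)$. Then

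$$|\{w_+-w(t)\ge c_0\}\cap B_R|\ge\frac\mu{32M}\qquad\text{for a.e. }t\in(-\tau,0).$$

Choose $\kappa_2\ge\kappa_1$ with $L_0e^{-(p-1)\kappa_2}\le c_0$. On $\{z>\kappa_2\}$, (7.3) gives $|y|<L_0$, and then (2.2) gives $w_+-w<c_0$. Therefore

$$|\{z(t)\le\kappa_2\}\cap B_R|\ge\frac\mu{32M}\qquad\text{for a.e. }t\in(-\tau,0).$$

Rescale $B_R$ to $B_1$, which replaces $\tau$ by $\tau R^{-p}$. Let $K$ be the constant of Proposition 5.2 for

$$\nu=\frac{\mu}{32MR^N},\qquad A=\frac{2L_0R^p}\tau.$$

Neither $\kappa_2$ nor $K$ depends on $\delta$. We may therefore fix

$$\delta=\tfrac12e^{-\kappa_2-K}.$$

Then $\kappa_2+K<Z(0)$. Proposition 5.2 at the level $\kappa_2$, with (2.4) and (2.2), yields

$$w\le w_+-2^{-1-p}\theta(\delta)\quad\text{on }B_{R/2}\times(-\tau/4,0).\tag{7.5}$$

All the steps are admissible with

$$R_*=\max\{3R,(2T)^{1/p}\},\qquad\varepsilon_*=\min\Big\{\frac\mu{8|B_R|},\,R^{-p}\delta^{p-1}\Big\}.$$

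Take $\rho_*=\min\{\frac12,(\tau/4)^{1/p}\}$, and let $\eta$ be the smallest of the gains in (7.2), (7.4) and (7.5). ∎

**The modulus.** Given $\alpha$, put

$$r_0=\min\{1,R_*(\varepsilon_*/M)^{1/p}\},\qquad r_n=r_0(\rho_*/R_*)^n.$$

Rescaling $Q_{r_n}$ to $Q_{R_*}$ makes $|f|\le\varepsilon_*$. As long as $\operatorname{osc}_{Q_{r_n}}u\ge\alpha$, each step lowers the oscillation of $w$ by $\eta$. That oscillation is at most $2M$ initially. Hence

$$\operatorname{osc}_{Q_{r_n}}u<\alpha\qquad\text{for }n>2M/\eta.\tag{7.6}$$

This proves the existence of $\varpi$. Every interior point $(x_0,t_0)$ lies inside the cylinders $(x_0,t_0+r^p/2)+Q_r$, and the estimate applies to these uniformly for small $r$. So $u$ has a continuous representative.

**Explicit moduli.** Let $\theta(s)=cs^q$ with $q\le p-1$. Splitting (2.3) dyadically gives

$$L^\pm(\kappa_1)\ge c\sum_{j\ge0:\ 2^{j+1}\delta\le\delta_1}(2^{j+1}\delta)^{1-p}(2^j\delta)^q.$$

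Here $\delta_1$ is a fixed multiple of $\alpha$, and $L_0=C\alpha^{1-p}$. So both $L^\pm(\kappa_1)\ge L_0$ if we choose

$$\delta=C^{-1}\alpha^{C}\quad(q<p-1),\qquad\delta=\exp(-C\alpha^{1-p})\quad(q=p-1),$$

with $C$ large. Then only Steps 1 and 2 are needed. We can take $\eta=\varepsilon_*=\delta^{p-1}$, $\rho_*=\frac12$ and $R_*=\max\{2,(2T)^{1/p}\}$. By (7.6), $\operatorname{osc}_{Q_r}u<\alpha$ whenever $\log(1/r)\ge C\delta^{-C}$. Solving for $\alpha$ gives the moduli in Theorem 1.

## 8. Lower-order terms

It remains to prove case (I) under (1.3). We reduce it to (1.2) by compactness.

**Lemma 8.1.** *Assume (I). For $\alpha,\rho\in(0,1)$ there is $\nu>0$, depending only on $\alpha$, $\rho$ and the data, such that*

$$|\{u>k\}\cap Q_\rho|\le\nu\quad\Longrightarrow\quad u\le k+\alpha\ \text{ on }Q_{\rho/2}.$$

*The same holds for $-u$.*

*Proof.* Taking $\nu<|Q_\rho|$, we may assume $k\ge\varphi(-M)$. Put

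$$k_n=k+\alpha(1-2^{-n}),\qquad\rho_n=\tfrac\rho2(1+2^{-n}),\qquad Y_n=|\{u>k_n\}\cap Q_{\rho_n}|.$$

Use Lemma 2.1 with $\gamma(u)=(u-k_n)_+$ and $\Psi(-M)=0$. By (2.1),

$$c(u-k_n)_+^{q+1}\le\Psi(w)\le4M^2\chi_{\{u>k_n\}}.$$

Let $\psi_n$ be a standard space-time cutoff, equal to $1$ on $Q_{\rho_{n+1}}$ and to $0$ on the parabolic boundary of $Q_{\rho_n}$. Test with $\psi_n^p$, and use (1.3) and Young's inequality. With $C$ now also depending on $\alpha$ and $\rho$,

$$\sup_t\int(u-k_n)_+^{q+1}\psi_n^p+\iint|\nabla((u-k_n)_+\psi_n)|^p\le C^{n+1}Y_n.$$

For $t>-\rho_{n+1}^p$ let $a(t)=|\{u(t)>k_{n+1}\}\cap B_{\rho_{n+1}}|$. The first term gives $a(t)\le C^{n+1}Y_n$. Sobolev's inequality gives

$$a(t)\le C^{n+1}a(t)^{1/N}\int|\nabla((u-k_n)_+\psi_n)|\,dx.$$

Integrating in time and using Hölder's inequality, we get $Y_{n+1}\le C^{n+1}Y_n^{1+1/N}$. Hence $Y_n\to0$ if $Y_0$ is small. ∎

Suppose that no modulus exists for some fixed data. Then there are $\alpha\in(0,1)$, radii $r_j\to0$, and solutions $u_j=\varphi_j(w_j)$ with $\operatorname{osc}_{Q_{r_j}}u_j\ge6\alpha$.

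Let $\varpi$ be the modulus from Section 7 with $\Lambda$ replaced by $(2\Lambda)^p$. Fix $\rho<1$ with $\varpi(\rho)\le\alpha$. Rescale $Q_{r_j}$ to $Q_{\rho/2}$. For large $j$ the rescaled solutions are defined on $Q_2$. They satisfy (1.3) with $M$ replaced by numbers $M_j\to0$, and

$$\operatorname{osc}_{Q_{\rho/2}}u_j\ge6\alpha.\tag{8.1}$$

*Compactness.* Lemma 2.1 with $\gamma(u)=u$ bounds $\nabla u_j$ in $L^p(Q_{3/2})$. So $F_j$ is bounded, and $f_j\to0$, in $L^{p'}(Q_{3/2})$, where $p'=p/(p-1)$.

Integrate the equation over $(t,t+h)$, and test with $(u_j(t+h)-u_j(t))\psi$, where $\psi$ is the cutoff between $B_1$ and $B_{3/2}$. By (2.1),

$$\int_{-1}^{-h}\!\int_{B_1}|u_j(t+h)-u_j(t)|^{q+1}\le Ch.$$

By the Kolmogorov–Riesz and Arzelà–Ascoli theorems, a subsequence satisfies:

- $u_j\to u$ a.e. in $Q_1$, and $\nabla u_j\rightharpoonup\nabla u$ in $L^p(Q_1)$;
- $w_j\rightharpoonup w$ weakly-$*$ in $L^\infty(Q_1)$, and $F_j\rightharpoonup F$ in $L^{p'}(Q_1)$;
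- $\varphi_j\to\varphi$ locally uniformly, where $\varphi$ satisfies (2.1).

The inequalities $(u_j-\varphi_j(\ell))(w_j-\ell)\ge0$, $\ell\in\mathbb R$, pass to the limit. Since $\varphi$ is continuous, they give $u=\varphi(w)$. Also $\partial_tw=\operatorname{div}F$.

*Structure of the limit.* Let $\Psi_j(\ell)=\int_0^\ell\varphi_j$ and $\Psi(\ell)=\int_0^\ell\varphi$. By convexity,

$$\varphi_j(w)(w_j-w)\le\Psi_j(w_j)-\Psi_j(w)\le u_j(w_j-w).$$

Both outer terms tend weakly to zero, so $\Psi_j(w_j)\to\Psi(w)$ in $\mathcal D'$. Apply Lemma 2.1 with $\gamma(u)=u$ to $u_j$ and to $u$. It follows that $F_j\cdot\nabla u_j\to F\cdot\nabla u$ in $\mathcal D'$.

We have, with uniform errors,

$$|\nabla u_j|^p\le F_j\cdot\nabla u_j+o(1),\qquad|F_j|^{p'}\le(2\Lambda)^{p'}F_j\cdot\nabla u_j+o(1).$$

Weak lower semicontinuity gives $|\nabla u|^p\le F\cdot\nabla u$ and $|F|^{p'}\le(2\Lambda)^{p'}F\cdot\nabla u$. The latter implies $|F|\le(2\Lambda)^p|\nabla u|^{p-1}$.

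Section 7 therefore applies to the limit, and $\operatorname{osc}_{Q_\rho}u\le\alpha$. By convergence in measure and Lemma 8.1, for large $j$,

$$\inf_{Q_\rho}u-2\alpha\le u_j\le\sup_{Q_\rho}u+2\alpha\quad\text{on }Q_{\rho/2}.$$

This contradicts (8.1), and Theorem 1 is proved. ∎

## 9. Proof of Theorem 2

The hypothesis forces $p<N$. Put $a=(N-p)/(p-1)$ and $q_*=N/a$, so that $q>q_*$.

For $t<0$ we seek $u=V(r)$ and $w=W(r)$, where $r=|x||t|^{-1/p}$ and $V,W$ are constant near $r=0$. The equation $\partial_tw=\Delta_pu$ becomes

$$\big(r^{N-1}|V'|^{p-2}V'\big)'=\tfrac1pr^NW'\quad\text{in }\mathcal D'(0,\infty).\tag{9.1}$$

*The profile.* For $\Phi\in C[0,1]$ with $\varepsilon/2\le\Phi\le\varepsilon$, define

$$\xi(v)=a\int_0^v\Phi(\sigma)^{-\frac1{p-1}}\,d\sigma,\qquad(\mathcal S\Phi)(v)=\varepsilon-\frac qp\int_0^v\xi(\sigma)^{-q_*}\sigma^{q-1}\,d\sigma.$$

Since $\xi(v)\ge a\varepsilon^{-1/(p-1)}v$, the last integrand is at most

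$$C\varepsilon^{N/(N-p)}\sigma^{q-q_*-1}.$$

This is integrable because $q>q_*$. For small $\varepsilon$, the map $\mathcal S$ therefore sends the closed convex set $\{\varepsilon/2\le\Phi\le\varepsilon\}$ continuously into an equicontinuous subset of itself. Schauder's theorem [14, Corollary 11.2] gives a fixed point $\Phi$.

Put $r_0=\xi(1)^{-1/a}$ and $\lambda_0=p\Phi(1)r_0^{-N}$. Define

$$V(r)=\begin{cases}1,&r\le r_0,\\ \xi^{-1}(r^{-a}),&r>r_0,\end{cases}\qquad W=V^q+\lambda_0\chi_{\{r<r_0\}}.$$

Then $V$ is continuous, and $W\in V^q+\lambda_0H(V-1)$.

For $r>r_0$ we have $V'=-r^{-a-1}\Phi(V)^{1/(p-1)}$. Since $(a+1)(p-1)=N-1$,

$$r^{N-1}|V'|^{p-2}V'=-\Phi(V).$$

By the fixed-point equation and the identity $\xi(V)^{-q_*}=r^N$, the derivative of this flux is $\frac1pr^N(V^q)'$.

For $r<r_0$ both sides of (9.1) vanish. At $r_0$ the flux jumps by $-\Phi(1)$ and $W$ jumps by $-\lambda_0$. These jumps match in (9.1) by the choice of $\lambda_0$. So (9.1) holds.

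*Passing through $t=0$.* For $r>r_0$ we have $V+r|V'|\le Cr^{-a}$. Also $p(a+1)>N$, because $p<N$. Hence

$$\int_{\mathbb R^N}|\nabla u(t)|^p\,dx=C|t|^{N/p-1}.$$

As $t\uparrow0$, both $u$ and $w$ tend to zero boundedly at every $x\ne0$. Their extensions by zero to $t>0$ therefore form a local weak solution on $\mathbb R^N\times\mathbb R$.

If $q=1$, then $a>N$, and

$$\int_{\mathbb R^N}|\partial_tu(t)|^2\,dx=C|t|^{N/p-2}.$$

This is integrable near $t=0$, so $\partial_tu\in L^2_{\rm loc}$.

Finally, the pair $hu(x,h^{p-1-q}t)$, $h^qw(x,h^{p-1-q}t)$ solves the equation for the graph $|u|^{q-1}u+\lambda_0h^qH(u-h)$. Choose $h=(\lambda/\lambda_0)^{1/q}$. ∎
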